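\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\sv}{\mathsf v}
\newcommand{\sz}{\mathsf z}
\newcommand{\sg}{\mathsf g}
\newcommand{\sr}{\mathsf r}
\newcommand{\sq}{\mathsf s}
\newcommand{\sM}{\mathsf M}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\smallskip({\it #1.})}

\title[Viscous shocks under bounded perturbation]{Orbital stability of viscous shock waves of $2\times2$ systems under bounded, nondecaying perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

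\begin{document}

\begin{abstract}
We consider systems of two viscous conservation laws that are genuinely nonlinear at the endstates of a shock. We show that spectrally stable Lax and undercompressive profiles of any amplitude are orbitally stable under all perturbations small in $W^{k,\infty}$, with no condition of decay, periodicity or mass. The solution converges uniformly to the translates of the profile if and only if the averages of the initial perturbation over long intervals tend uniformly to zero. For the isentropic Navier--Stokes equations with convex pressure the result is unconditional. The main step is a Glimm--Lax type bound on the total variation along horizontal and vertical segments.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We prove that spectrally stable viscous shocks of systems of two conservation laws are orbitally stable under perturbations that are small and smooth but otherwise arbitrary, and we determine which of these perturbations die out. The Evans function theory of shock stability has been built on localized data: decay like $(1+|x|)^{-3/2}$ in \cite{HZ,RZ}, and integrability in \cite{MZ2} for Lax waves and in the work of Yang and Zumbrun \cite{YZ} for undercompressive waves. Here nothing is required at spatial infinity.

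Let $\bar U(x)$, with limits $U_\pm$ at $\pm\infty$, be a standing shock profile of
\begin{equation}\label{eq}
U_t+f(U)_x=(B(U)U_x)_x,\qquad U=(U^I,U^{II})\in\R^2,
\end{equation}
where $f$ and $B$ are smooth. Put $A_\pm=df(U_\pm)$ and $B_\pm=B(U_\pm)$. We assume the following.

\medskip
(A1) Near the closure of the profile, either (a) $\Re\,\sigma(B)>0$, or (b) $B=\operatorname{diag}(0,b(U))$ with $b>0$, and $f^I=\alpha U^I+\alpha'U^{II}$ with constants $\alpha\ne0$ and $\alpha'$.

(A2) The eigenvalues $a_1^\pm<a_2^\pm$ of $A_\pm$ are real and nonzero, and for some $\theta>0$ and all $\xi\in\R$,
$\Re\,\sigma(-i\xi A_\pm-\xi^2B_\pm)\le-\theta\xi^2/(1+\xi^2)$.

(A3) Both characteristic fields are genuinely nonlinear at $U_+$ and at $U_-$.
\medskip

Case (b) is the form of gas dynamics in Lagrangian coordinates. In that case the inequality in (A2) amounts to $\alpha'\,\partial f^{II}/\partial U^I>0$ at $U_\pm$, so a diagonal symmetrizer puts \eqref{eq} in the class of \cite{MZ2,RZ}. Between the endstates we assume neither hyperbolicity nor genuine nonlinearity.

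A field is \emph{incoming} if $a_i^+<0$ or $a_i^->0$, and \emph{outgoing} otherwise. We suppose that the shock is of Lax type (three incoming fields) or of undercompressive type (fewer than three). Let
\[
Ly=\big(B(\bar U)y_x+(dB(\bar U)y)\bar U'-df(\bar U)y\big)_x
\]
be the linearized operator and $D(\lambda)$ its Evans function \cite{ZH,MZ1}. The remaining hypotheses are those of \cite{YZ}.

\medskip
(H1) The profile is unique up to translation.

($\mathcal D$) The only zero of $D$ in $\{\Re\lambda\ge0\}$ is a simple zero at $\lambda=0$.

\subsection{Main results}
We use the uniformly local norm and the asymptotic mean
\[
\|w\|=\sup_{x}|w|_{H^k(x,x+1)}\le C|w|_{W^{k,\infty}},\qquad
\fm(w)=\limsup_{r\to\infty}\ \sup_x\frac1r\Big|\int_x^{x+r}w(y)\,dy\Big|.
\]

\begin{theorem}\label{main}
Assume (A1)--(A3), (H1) and ($\mathcal D$). There are an integer $k$ and constants $\eps_0,C>0$ with the following property. If $\eps:=\|\tilde U_0-\bar U\|\le\eps_0$, then the solution $\tilde U$ of \eqref{eq} with data $\tilde U_0$ is global, and there is a $C^1$ function $\delta(t)$ such that $w(x,t)=\tilde U(x+\delta(t),t)-\bar U(x)$ satisfies
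\begin{equation}\label{stab}
\|w(t)\|+|\dot\delta(t)|\le C\eps^{1/50}\qquad(t\ge0).
\end{equation}
With $\fm=\fm(\tilde U_0-\bar U)$,
\begin{equation}\label{asym}
\inf_{t\ge0}|w(t)|_{L^\infty}\ge\fm,\qquad
\limsup_{t\to\infty}\big(\|w(t)\|+|\dot\delta(t)|\big)\le C\fm .
\end{equation}
Moreover, for all $x\in\R$ and $t,\tau>0$,
\begin{equation}\label{var}
\int_x^{x+\tau}|w_x(y,t)|\,dy+\int_t^{t+\tau}|w_t(x,s)|\,ds\le C\Big(\eps^{1/50}+\frac\tau t\Big).
\end{equation}
\end{theorem}

Thus a small perturbation is damped out, modulo translation, exactly when $\fm=0$. This holds if the perturbation tends to zero at infinity, however slowly, and in particular if it lies in some $L^p$ with $p<\infty$. It also holds if the perturbation is asymptotic at each end to an almost periodic function of mean zero. The exponent $1/50$ comes from a crude treatment of an initial time interval. At large times \eqref{asym} gives a bound linear in $\eps$.

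\begin{corollary}\label{ns}
Theorem \ref{main} applies, in the frame of the shock, to every viscous shock of
\[
v_t-u_x=0,\qquad u_t+p(v)_x=(b(v)u_x)_x,\qquad p'<0<p'',\quad b>0,
\]
whatever its amplitude.
\end{corollary}

\subsection{Discussion and open problems}
Relative entropy methods treat perturbations of finite energy without assuming integrability; see \cite{KVW,KMV} for weak shocks. Large perturbations of isentropic shocks of any strength are studied in \cite{NS}. The results known to us for nondecaying perturbations of systems concern special far fields. Huang and Yuan \cite{HY} treat periodic perturbations of isentropic shocks under a condition of zero-mass type, and Chang and Zhao \cite{CZ} treat certain quasiperiodic perturbations of high frequency. For scalar laws, where the maximum principle is available, a sharp criterion for bounded perturbations is given in \cite{S}. The examples there show that the shock position can be unbounded, so one should not expect a bound on $\delta$ itself. To our knowledge, Theorem \ref{main} is the first stability result for viscous shocks of such systems in a full neighborhood of bounded data, even for weak shocks in gas dynamics.

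The difficulty is that the perturbation need not stay in the linear regime. It can steepen into infinitely many weak shocks, which cross each other and strike the main shock for all time. Its energy is infinite, and in general there are no invariant regions. For inviscid $2\times2$ systems near a constant state, Glimm and Lax \cite{GL} overcame this by using genuine nonlinearity to make the total variation decay. We follow their strategy. The use of conservation to recover the amplitude from the variation is also found in \cite{BCM}.

The required variation estimates are modeled on those of Bianchini and Bressan \cite{BB} for $B=\mathrm{Id}$, and we use versions of their length, area and transversal functionals. Their wave decomposition is not available for general $B$. We replace it by an exact diagonalization in an algebra of causal operators (Section \ref{s:dec}). The resulting scalar equations are nonlocal and have no maximum principle, and Section \ref{s:aux} supplies a substitute. The shock layer is coupled to the far field through the second integral in \eqref{var}, which plays the role of the vertical estimate of \cite{YZ}. Condition ($\mathcal D$) enters only through Proposition \ref{lin}.

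Several questions remain open. We use the restriction to two equations to remove the quadratic interaction of different families; with more equations, three-wave resonances survive. We do not treat overcompressive shocks, or degenerate viscosity with a nonlinear hyperbolic equation. It would also be interesting to know whether \eqref{stab} holds with exponent $1$.

\section{Preliminaries}

\subsection{Nonlinear perturbation equations}
Fix $\varphi\in C_c^\infty$ with $\langle\varphi,\bar U'\rangle=1$, and determine $\delta(t)$ by $\langle\varphi,w(t)\rangle=0$. Then $\|w(0)\|\le C\eps$, and $W=\bar U+w$ solves
\begin{equation}\label{Weq}
W_t+q_x=0,\qquad q=f(W)-\dot\delta W-B(W)W_x.
\end{equation}
Pairing with $\varphi$ expresses $\dot\delta$ as a smooth functional of $w|_{\operatorname{supp}\varphi}$. In particular $|\dot\delta|\le C|w|_{L^2(\operatorname{supp}\varphi)}$ and $|\ddot\delta|\le C|w_t|_{L^2(\operatorname{supp}\varphi)}$. We may write \eqref{Weq} as
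\begin{equation}\label{pert}
w_t-Lw=\dot\delta\bar U'+\mathcal N,\qquad|\mathcal N|_{L^\infty}\le C\|w\|^2.
\end{equation}
By the usual local theory in uniformly local spaces, a solution with $\|w(t)\|$ small continues to time $t+1$, and its norm grows by at most a fixed factor.

We write $X=(x,t)$, $Y=(y,s)$ and $|X|=|x|+|t|$. A kernel is \emph{causal} if it vanishes for $s>t$. The \emph{envelope} of a function $\phi$ is
\[
\phi^*(X)=\sup_{Y:\ s\le t}e^{-\eta|X-Y|}|\phi(Y)|,
\]
and $\phi^\sharp$ is the sum of the envelopes of $\phi$ and its derivatives up to a fixed order. The rate $\eta>0$ may decrease from line to line. The order may increase a finite number of times, and $k$ is taken large enough to allow for this.

Note that $|\phi(Y)|\le C\phi^*$ on a unit box in the future of $Y$. Hence the envelope with a smaller rate $\eta'$ is at most
\begin{equation}\label{rates}
C\int e^{-\eta'|x-y|}\phi^*(y,t)\,dy+C\int_{s\le t}e^{-\eta'|X-Y|}\phi^*(Y)\,dY .
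\end{equation}
So lowering the rate changes only the constant in an integral bound that is uniform under translation.

\subsection{Linearized estimates}
Let $l_i^\pm$ be left eigenvectors of $A_\pm$, and set
\[
\In_Ry=\sum_{a_i^+<0}|l_i^+y(R)|+\sum_{a_i^->0}|l_i^-y(-R)|.
\]

\begin{proposition}[\cite{ZH,MZ1,RZ}]\label{lin}
Under the hypotheses of Theorem \ref{main}:

(i) $|e^{Lt}|_{L^\infty\to L^\infty}\le C(1+t)$.

(ii) $(\lambda-L)^{-1}$ is bounded on $L^\infty$ and analytic near $i\R\setminus\{0\}$.

(iii) If $y$ is bounded, $Ly\in\R\bar U'$ and $\langle\varphi,y\rangle=0$, then $|y|_{L^\infty}\le C_0\In_Ry$ for all large $R$.
\end{proposition}

\begin{proof}
The Green function splits as $H+\bar U'(x)e(y,t)+\tilde G$; see \cite[Proposition 3.1]{RZ}, and \cite{HZ} in case (a). Here $H$ is a point mass of weight $O(e^{-\eta t})$, $|e(\cdot,t)|_{L^1}\le C(1+t)$, and $\tilde G$ is bounded by finitely many moving heat kernels plus $Ce^{-\eta(|x-y|+t)}$. Integration in $y$ gives (i). For $\lambda\in i\R\setminus\{0\}$, (A2) and $D(\lambda)\ne0$ give an exponential dichotomy on $\R$ for the eigenvalue equation, whence (ii).

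For (iii), write $D=\det(Y_j^-,Y_j^+)|_{x=0}$, with analytic bases $Y_j^\pm$ of solutions of the eigenvalue equation. At $\lambda=0$ these span the solutions whose limit at $\pm\infty$ exists and has no incoming part. We may take $Y_1^\pm$ to be fast decaying modes equal to $\bar U'$ at $\lambda=0$. Then $\partial_\lambda Y_1^\pm$ decay at $\pm\infty$ and solve $Ly=\bar U'$.

The functions $y$ in (iii) form a finite-dimensional space and converge exponentially at $\pm\infty$. Suppose $Ly=c\bar U'$ and the limits have no incoming part. Then $y-c\,\partial_\lambda Y_1^\pm\in\operatorname{span}Y_j^\pm$. Since $D'(0)\ne0$, this forces $c=0$, then $y\in\R\bar U'$, and so $y=0$. Thus $\In_\infty$ is a norm on this space, and $\In_R\to\In_\infty$.
\end{proof}

The next lemma says that the shock layer is controlled by the waves that enter it. Put $\mathcal Py=y_t-Ly+\langle\varphi,Ly\rangle\bar U'$.

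\begin{lemma}\label{layer}
There is $C$ such that, for every large $R$ and every $\epsilon>0$, there is $R'\ge R$ with the following property. Let $y\in C^3$ satisfy $\langle\varphi,y(t)\rangle=0$, let $J$ be a time interval, $J'=J+[-R',0]$, and $p\in\{1,\infty\}$. Then
\begin{multline*}
\sup_{|x|\le R}|y(x,\cdot)|_{L^p(J)}\le C|\In_Ry|_{L^p(J)}\\
+\epsilon\sup_{|x|\le R',\,|\beta|\le3}|\partial^\beta y(x,\cdot)|_{L^p(J')}
+R'\sup_{|x|\le R'}|\mathcal Py(x,\cdot)|_{L^p(J')}.
\end{multline*}
\end{lemma}

\begin{proof}
First let $y$ be a bounded solution of $\mathcal Py=0$, $\langle\varphi,y\rangle=0$ on $t\le0$. Then $\tilde y=y+\bar U'\int_0^t\langle\varphi,Ly\rangle$ solves $\tilde y_t=L\tilde y$. By (i) it continues to a solution of at most linear growth for all $t$. By (ii) its Fourier transform in $t$ is supported at the origin, so $\tilde y$ is affine in $t$. Hence $y=\tilde y-\langle\varphi,\tilde y\rangle\bar U'$ is stationary, and (iii) applies to it.

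It follows that, for $R'$ large and $\mathcal O=[-R',R']\times[-R',0]$,
\[
\sup_{|x|\le R}|y(x,0)|\le2C_0\In_Ry(0)+\epsilon|y|_{C^3(\mathcal O)}+R'|\mathcal Py|_{C(\mathcal O)}.
\]
Otherwise, normalizing the left side to $1$ and letting $R'\to\infty$, we would obtain by Ascoli's theorem a solution as above with $1\le|y|_{L^\infty}\le C_0\In_Ry\le1/2$.

By the Hahn--Banach theorem, each component of $y(x,0)$ is therefore a sum of integrals of the incoming components, of the derivatives $\partial^\beta y$, and of $\mathcal Py$, against fixed measures of mass $O(1)$, $O(\epsilon)$ and $O(R')$. Apply this identity to the time translates of $y$, use Minkowski's inequality, and rename $\epsilon$ and $R'$.
\end{proof}

\subsection{Nonlinear damping estimate}

\begin{proposition}\label{damping}
As long as $\|w\|$ remains small,
\begin{align}
\|w(t)\|&\le Ce^{-\eta t}\|w(0)\|+C\sup_{0\le s\le t}e^{-\eta(t-s)}|w(s)|_{L^\infty},\label{damp1}\\
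(w_t)^\sharp(X)&\le Ce^{-\eta t}+C\int_{0\le s\le t}\big(e^{-\eta|X-Y|}+e^{-\eta|(0,t)-Y|}\big)|w_t(Y)|\,dY.\label{damp2}
\end{align}
\end{proposition}

\begin{proof}
We insert the weight $\varrho=e^{-2\eta\langle x-x_0\rangle}$ in the argument of \cite{MZ2}. Let $(y,j)$ be $(w,k)$ or $(w_t,k-2)$, and $\partial=\partial_x$. In case (a), use $\int\varrho\,\partial^jy\cdot S\partial^jy$, where $S(x)>0$ and $SB(\bar U)>0$. In case (b), with $b=b(\bar U)$, use
\[
\int\varrho\Big(\psi\big(|\partial^jy^I|^2+2\alpha'b^{-1}\partial^jy^I\,\partial^{j-1}y^{II}\big)+\epsilon|\partial^jy^{II}|^2\Big).
\]
In the time derivative of the first part, the terms $\partial^jy^I\,\partial^{j+1}y^{II}$ cancel up to $O(\|w\|)$. The coefficient of $\varrho|\partial^jy^I|^2$ is $\alpha\psi'-c(x)\psi+O(\eta+\|w\|)$, where $c$ is bounded and has positive limits at $\pm\infty$. Since $\alpha\ne0$, some $\psi(x)$ bounded above and below makes this uniformly negative. For small $\epsilon$, the remaining terms are absorbed, after interpolation, by this term and the parabolic dissipation.

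Adding a multiple of $\int\varrho|y|^2$, we get an energy $E$, equivalent to the squared weighted $H^j$ norm, with
\[
E'+2\eta E\le C\int\varrho|y|^2+C|y|^2_{L^2(\operatorname{supp}\varphi)}.
\]
This gives \eqref{damp1}. For $y=w_t$, put $I(X)=\int_{s\le t}e^{-\eta|X-Y|}|y|\,dY$. Sobolev embedding and the equation give
$y^\sharp(X)^2\le Ce^{-2\eta t}+C(y^\sharp I)(X)+C(y^\sharp I)(0,t)$.
Absorbing $y^\sharp$, first at $x=0$ and then in general, gives \eqref{damp2}.
\end{proof}

\section{Auxiliary estimates}\label{s:aux}
This section concerns scalar equations that are close to the heat equation but do not preserve positivity. Let $P$ be the causal kernel of $(1+\partial_t-\partial_x^2)^{-8}$, and let $K=e^{-|X|/4}1_{t>0}$. Then $P>0$ for $t>0$, and $P$, $P_x$ and their gradients are $O(K)$. Let $Q$ and $Q'$ be operators with causal scalar kernels such that
\begin{equation}\label{Q}
Q=P+\partial_x^2E_0+\partial_xE_1,\qquad|Q-P|+|Q'-P_x|+|E_0|\le\nu K,\qquad|E_1|\le\nu_1K.
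\end{equation}
Here kernels at $(X,Y)$ are compared with $K(X-Y)$, $\nu_1\le\nu$, and $\nu$ is a small absolute constant.

A \emph{pair with source $g$} is a bounded continuous function $F=(F^0,F^1)$ on $\{t\le T\}$, with values in $\R^d\times\R^d$, $d\le2$, such that
\begin{equation}\label{pair}
|F-QF|+|F^1-Q'F^0|\le g+\nu|F|.
\end{equation}
The pair is \emph{strict} if this holds without the term $\nu|F|$. Put $n=F/|F|$, with $n$ a fixed unit vector where $F=0$, and
\[
D_P(X)=\int P(X-Y)\big(1-n(X)\cdot n(Y)\big)|F(Y)|\,dY.
\]
Define $D_Q$ and $D_K$ in the same way. On a half-plane $\mathbb H=\{t\le T'\}$, $T'\le T$, and with $\kappa=1/100$, set
\[
\sM(X)=\sup_{\mathbb H}e^{-\kappa|X-Y|}|F(Y)|,\quad
\sE(X)=\int_{\mathbb H}e^{-\kappa|X-Y|/8}D_P(Y)\,dY+\sup_{\mathbb H}e^{-\kappa|X-Y|/8}g(Y).
\]

\begin{lemma}\label{coer}
There are absolute constants $\nu,c,C>0$ such that, for every pair and every $X\in\mathbb H$:

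(i) if $\sE(X)<c\,\sM(X)$, then $|F^1(X)|<|F^0(X)|$;

(ii) $D_K(X)\le C(D_P(X)+\sE(X))$.
\end{lemma}

\begin{proof}
Assume $F\not\equiv0$ on $\mathbb H$. All balls $B_r(X)$ are intersected with $\mathbb H$. Call $X$ \emph{regular} if $\sM(X)\le4|F(X)|$ and $\sE(X)\le c|F(X)|$.

\step{Local structure} Given $\epsilon>0$, if $c$ and $\nu$ are small and $X$ is regular, then
\begin{equation}\label{expo}
\Big|\frac{F(Y)}{|F(X)|}-e^{a(y-x)+a^2(s-t)}(n^0,an^0)\Big|\le\epsilon\quad\text{on }B_8(X)
\end{equation}
for some $|a|\le\kappa$ and some unit vector $(n^0,an^0)$.

To see this, take a sequence with $c,\nu\to0$, $X=0$ and $|F(0)|=1$. Then $|F|\le4e^{\kappa|Y|}$, and $F-P*F$ and $F^1-P_x*F^0$ tend to zero locally uniformly. Since $P*F$ is equicontinuous, a subsequence converges locally uniformly. The limit satisfies $F=P*F$ and $F^1=F^0_x$. As $P*|F|-|P*F|\le D_P\to0$ in $L^1_{\rm loc}$, the limit has constant direction. Hence $|F|=e^{ax}r(t)$ with $|a|\le\kappa$ and $(1-a^2+\partial_t)^8r=r$. All characteristic roots other than $a^2$ have real part below $-\kappa$, and the growth bound as $t\to-\infty$ excludes them. This proves \eqref{expo}. We fix $\epsilon\ll\kappa$.

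\step{Oscillation of $n$} Let $\bar n(X)$ be the mean of $n$ over $[x-1,x+1]\times[t-5,t-4]$. If $|F|\ge\sM(X)/8$ on that box, positivity of $P$ and Jensen's inequality give
\begin{equation}\label{osc}
|n(Z)-\bar n(X)|^2\le C\frac{D_P(Z)}{\sM(X)}\ \text{ on }B_3(X),\qquad
\int_{B_3(X)}|n-\bar n(X)|^2\le C\frac{\sE(X)}{\sM(X)}.
\end{equation}
By \eqref{expo} this applies within distance $1$ of a regular point. Put $\bar a=\bar n^0\cdot\bar n^1/|\bar n^0|^2$. For regular $X$ and $|X'-X|\le1$ we get $\bar a(X)=a+O(\epsilon)$ and
\begin{equation}\label{slope}
|\bar a(X')-\bar a(X)|\le C(\sE/|F|)^{1/2}(X).
\end{equation}

\step{There are no steep points} Call a regular point \emph{steep} if $|\bar a|\ge\kappa/2+C'(\sE/|F|)^{1/2}$ there. Here $C'$ is large, and $c$ is then so small that $C'\sqrt c\le\kappa/4$.

Suppose $\sE(X)\le c\,\sM(X)$, and let $Y$ attain the supremum defining $\sM(X)$. Then $\sM(Y)=|F(Y)|$ and $Y$ is regular. If $|X-Y|\ge1$, then $|F|\le e^{-\kappa}|F(Y)|$ at the point of $[X,Y]$ at distance $1$ from $Y$. By \eqref{expo}, $|\bar a(Y)|\ge3\kappa/4$, so $Y$ is steep.

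Now let $X$ be steep and $X'=X+(\operatorname{sgn}\bar a(X),0)$. By \eqref{expo}, $|F(X')|\ge e^{\kappa/4}|F(X)|$, so $\sE/|F|$ drops by a factor $e^{-\kappa/8}$ or better. If $\sM(X')\le4|F(X')|$, then $X'$ is steep, by \eqref{slope} and the choice of $C'$. If not, the point $Y$ attaining $\sM(X')$ has $|F(Y)|>4|F(X)|$. It then lies outside $B_2(X)$, and is steep by the preceding paragraph. In either case there is a steep point where $|F|$ is larger by a factor $e^{\kappa/4}$. Since $F$ is bounded, no steep point exists.

\step{Conclusion} Every $X$ with $\sE(X)\le c\,\sM(X)$ is therefore within distance $1$ of a regular point. This gives (i) and \eqref{osc} at such points. At all other points the second inequality of \eqref{osc} is trivial.

Let $r=|X-Y|$. For $Z\in[X,Y]$ we have $\sM(Y)\sE(Z)/\sM(Z)\le e^{\kappa r}\sE(X)$. Chaining \eqref{osc} along the segment gives
\[
\int_{B_1(Y)}|n-\bar n(X)|^2|F|\le C(1+r)^2e^{\kappa r}\sE(X).
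\]
Also $\sM(X)|n(X)-\bar n(X)|^2\le C(D_P+\sE)(X)$. Summing against $K$ proves (ii).
\end{proof}

Let $\pi_0=e^{-\kappa|X|/16}1_{t>0}$, and let $\pi$ be the sum of $\pi_0$ and the measure $e^{-\kappa|x|/16}dx$ on $\{t=0\}$. Write $1-P=(\partial_t-\partial_x^2)P_1$ with $P_1=\sum_{j=1}^8(1+\partial_t-\partial_x^2)^{-j}\ge0$. The kernel $\Pi=\pi*P_1$ lies between two positive multiples of $\pi_0$.

\begin{proposition}[Length estimate]\label{length}
Let $F$ be a pair with source $g$, and $e$ a constant vector with $|e|\le1$. Suppose that $(n+e)\cdot(F-QF)\le2g$, as holds for every strict pair. Put $\rho=|F|+e\cdot F$ and $\bar\rho=\Pi*\rho$. Then
\[
\bar\rho_t+(j'_x+j'')_x+\tfrac14\pi*D_P\le Cg^*,\qquad|j'|+|j'_x|\le C\bar\rho,\qquad|j''|\le C\nu_1\bar\rho.
\]
\end{proposition}

\begin{proof}
We have $(1-Q)\rho+D_Q=(n+e)\cdot(F-QF)\le2g$ and $D_Q\ge D_P-\nu D_K$. Apply Lemma \ref{coer}(ii) at each $X$, with $\mathbb H$ the past of $X$. This gives $\pi*D_K\le C\pi*D_P+Cg^*$, and so $\pi*D_Q\ge\frac14\pi*D_P-Cg^*$ for small $\nu$. Convolve the first inequality with $\pi$, and take $j'=-\bar\rho-\pi*E_0\rho$ and $j''=-\pi*E_1\rho$. The bounds follow from $\pi*K\le C\pi_0$ and $|\pi_x|\le\pi$.
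\end{proof}

\begin{proposition}[Area estimate]\label{area}
Let $F,G$ be compactly supported strict pairs with $d=1$ and sources $g_F,g_G$. Then
\begin{multline*}
\int_{\{t\le T\}}\iint K(Z-X)K(Z-Y)\,|F^0(X)G^0(Y)-G^0(X)F^0(Y)|\,dX\,dY\,dZ\\
\le C\big(|F|_{L^\infty_tL^1_x}|g_G^*|_{L^1}+|G|_{L^\infty_tL^1_x}|g_F^*|_{L^1}\big).
\end{multline*}
\end{proposition}

\begin{proof}
Put $\Phi^{pp'}(X,Y)=F^p(X)G^{p'}(Y)-G^p(X)F^{p'}(Y)$. For fixed $Y$, $(\Phi^{0\cdot},\Phi^{1\cdot})$ is a strict pair in $X$ with $d=2$ and source $g(X;Y)=g_F(X)|G(Y)|+g_G(X)|F(Y)|$.

At $X=Y$ the matrix $\Phi$ is antisymmetric, so $|\Phi^{1\cdot}|=|\Phi^{0\cdot}|$. Lemma \ref{coer}(i) therefore gives $\sM(Y)\le C\sE(Y)$. Taking $\mathbb H$ to be the past of $Z$, we find
\[
\int K(Z-X)|\Phi(X,Y)|\,dX\le Ce^{2\kappa|Z-Y|}(\pi*D_P+g^*)(Z;Y).
\]
Let $\varpi(t)=\int\Pi\,dx$, which is comparable to $e^{-\kappa t/16}1_{t>0}$. The quantity to be bounded is at most
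\[
C\int_{t\le T}\int\varpi(t-s)\int(\pi*D_P+g^*)(z,t;Y)\,dz\,dY\,dt.
\]
The term in $g^*$ has the required size. For the other, let
$\mathsf A(t)=\iint\varpi(t-s)\varpi(t-s')|\Phi(Y',Y)|\,dY\,dY'$.
Since $|\Phi|$ is symmetric, Proposition \ref{length} with $e=0$ gives
\[
\tfrac12\mathsf A'(t)\le\int\varpi(t-s)\int\big(Cg^*-\tfrac14\pi*D_P\big)(z,t;Y)\,dz\,dY.
\]
Integrate in $t$, using that $\mathsf A$ is nonnegative and vanishes in the distant past.
\end{proof}

\section{Wave decomposition}\label{s:dec}
In this section $\|w\|\le\zeta$ on $[0,T]$, with $\zeta$ small. We work to the right of the shock; the left is symmetric. We use the original variable $x$ and put $\hat x=x-\delta(t)$. Functions of the shock frame, such as $w$ and $w_t$, are evaluated at $\hat x$. Since $|\dot\delta|\le C\zeta$, it does not matter in which frame envelopes are taken.

After a linear change of the unknown, $A:=A_+=\operatorname{diag}(a_1,a_2)$, and by (A3) we may arrange that $\partial a_i/\partial U_i=1$ at $U_+$. By (A2), the diagonal entries $\beta_i$ of $B_+$ are positive. Set
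\[
h(t)=(w_t)^\sharp(0,t),\qquad\sg=e^{-\eta|\hat x|}h+e^{-\eta t},\qquad\sg_+=e^{-\eta\hat x_+}h+e^{-\eta t}\qquad(t\ge0).
\]
Let $\chi(\hat x)$ be a cutoff equal to $0$ for $\hat x\le R_0$ and to $1$ for $\hat x\ge R_0+1$, with $R_0$ large and fixed.

\subsection{The outer solution}
We first remove the tail of the profile, with an error proportional to $w_t$ rather than $w$.

\begin{lemma}\label{outer}
There is a function $u$ on $\{t\le T\}$, vanishing for $t\le0$, such that $u^\sharp\le C\zeta$ and
\begin{equation}\label{ueq}
u_t+f(U_++u)_x-(B(U_++u)u_x)_x=O(\sg_+),\qquad u_t+\dot\delta u_x=\chi w_t+O(\sg_+).
\end{equation}
Moreover $u_x=0$ for $\hat x\le0$, and $u=w+O(\zeta e^{-\eta\hat x})$ for $\hat x\ge0$, $t\ge1$. The error bounds also hold for derivatives.
\end{lemma}

\begin{proof}
Work in the shock frame. For fixed $t$, consider the profile equation
\[
B(\Psi)\Psi_x=f(\Psi)-\dot\delta\Psi-q(0,t).
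\]
In case (b) it is a scalar equation, after elimination of $\Psi^I$. The point $U_+$ is a hyperbolic rest point of the unperturbed equation \cite[Lemma 2.1]{RZ}, so there is a nearby rest point $\Psi_\infty(t)$. Let $\Psi(x,t)$, $x\ge R_0$, be the orbit on its stable manifold whose stable component at $R_0$ is that of $W(R_0,t)$.

The parameters are within $C\zeta$ of their unperturbed values, and their time derivatives are $O(h)$. So, for a fixed $\eta'>0$, the tail $\Psi-\Psi_\infty$ equals $\bar U-U_++O(\zeta e^{-\eta'x})$, and its time derivative is $O(he^{-\eta'x})$.

By \eqref{Weq}, $W$ solves the same equation up to the error $\int_0^xw_t=O(he^{2\eta x})$. Take $\eta\ll\eta'$. The difference $W-\Psi$ is bounded and has no stable component at $R_0$, so the exponential dichotomy gives $W-\Psi=O(he^{2\eta x})$. Its $x$-derivatives are bounded in the same way by the equation, and its $t$-derivatives directly.

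Put $u=\Psi_\infty-U_++\chi(W-\Psi)$ and $\mathcal F(V)=(f(V)-\dot\delta V-B(V)V_x)_x$. Since $\mathcal F(\Psi)=\mathcal F(\Psi_\infty)=0$, the quantity $\mathcal F(W-\Psi+\Psi_\infty)-\mathcal F(W)$ is a mixed second difference. It is thus bounded by products of $W-\Psi$ with $\Psi-\Psi_\infty$ and their derivatives. This gives \eqref{ueq} where $\chi=1$. Elsewhere all terms are $O(h)$. Finally, cut $u$ off in time on $[0,1]$.
\end{proof}

\subsection{Diagonalization}
Extend $u$ smoothly past $t=T$, keeping it of size $C\zeta$. By causality, nothing below depends on the extension.

Let $\mathfrak A$ be the Banach algebra of causal operators that are bounded on $H^j_\omega=e^{\omega\cdot X}H^j(\R^2)$, uniformly for $|\omega|\le\eta$ and $|j|$ up to a fixed large order. Write $(\mu,\lambda)$ for the symbols of $(\partial_x,\partial_t)$. A symbol that is analytic and bounded on the tube $|\Re\mu|\le\eta$, $\Re\lambda\ge-\eta$ defines an element of $\mathfrak A$ of norm at most its supremum.

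Decomposition into unit cells, with the best $\omega$ for each cell, gives $(\mathcal Tv)^\sharp\le Cv^\sharp$ for $\mathcal T\in\mathfrak A$. Here causality lets us replace $v$ by an extension of its past. Likewise, an operator bounded from $H^{-2}_\omega$ to $H^2_\omega$ for a set of $\omega$ has a kernel bounded by $C\inf_\omega e^{\omega\cdot(X-Y)}$.

Call $\mathcal T[u]$ \emph{admissible} if it is built from such multipliers, derivatives, and multiplications by smooth functions of $(u,u_x)$, by means of sums, products and the contraction principle in $\mathfrak A$. Then $\mathcal T[u]-\mathcal T[0]=O(\zeta)$. By translation invariance, $[\partial,\mathcal T[u]]=D\mathcal T[u](\partial u)$ for $\partial=\partial_x,\partial_t$. Further,
\begin{equation}\label{DT}
(D\mathcal T[u](\phi)v)^\sharp\le C\phi^\sharp v^\sharp,\qquad
\big((D\mathcal T[u]-D\mathcal T[0])(\phi)v\big)^\sharp\le C\zeta\phi^\sharp v^\sharp.
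\end{equation}
Indeed, differentiating the defining equations gives linear contractions for $D\mathcal T(\phi)$ in the space of operators $H^j_\omega\to H^j_{\omega+\omega'}$, with data bounded by finitely many derivatives of $e^{-\omega'\cdot X}\phi$.

\begin{lemma}\label{diag}
There are admissible operators $\mathcal S$, smoothing of any prescribed order, $\mathbf H$, invertible in $\mathfrak A$ and with rows $H_1,H_2$, and scalar $\Lambda_1,\Lambda_2$, such that
\begin{gather}
\nabla u=\mathcal S\nabla u+O(\sg_+),\qquad H_iu_t+\Lambda_iH_iu_x=O(\sg_+),\label{dec}\\
(\nabla u)^\sharp\le C\big((w_t)^\sharp+\sg_+\big),\label{gradu}\\
\Lambda_i=a_i-\beta_i\partial_x+\Upsilon_i+\mathcal E_i,\qquad|\mathcal E_i|_{\mathfrak A}\le C\zeta.\label{Lam}
\end{gather}
Here $\Upsilon_i$ is a multiplier with $|\Upsilon_i|\le\min(C|\mu|^2,\beta_i|\mu|/4)$ on the tube. The operators $\mathcal S[0]$ and $\mathbf H[0]$ fix constants, and $\Lambda_i[u]1=a_i(U_++u)$ for constant $u$.
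\end{lemma}

\begin{proof}
\step{Smoothing} Let $\mathcal L_0=\lambda+A\mu-B_+\mu^2$, and first take $\mu=i\xi$, $\Re\lambda\ge0$. Away from the origin,
\[
\mathcal L_0^{-1},\qquad\mu\mathcal L_0^{-1}B_+,\qquad\mu^2B_+\mathcal L_0^{-1}B_+
\]
are bounded. At bounded frequencies this is (A2). At high frequencies it follows from parabolicity in case (a), and from $|\det\mathcal L_0|\ge c(1+|\lambda+\alpha\mu|)(|\lambda|+\xi^2)$ in case (b).

Let $\Xi=(1+\lambda-\mu^2)^{-m}$ with $m$ large. For small $\gamma>0$ put $\mathcal K=(\mathcal L_0+\gamma\Xi)^{-1}$ and $S=\gamma\Xi\mathcal K$. Near the origin, the diagonal entries of $\mathcal L_0+\gamma\Xi$ have real part at least $c(\gamma+\xi^2)$ and differ by at least $c|\xi|$, while the other entries are $O(\xi^2)$. Its determinant is thus at least $c(\gamma+\xi^2)(\gamma+|\xi|)$ in modulus. Hence
\begin{equation}\label{Sb}
|S|\le C,\qquad|\mu S|+|S_{12}|+|S_{21}|\le C\sqrt\gamma,
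\end{equation}
with $C$ independent of $\gamma$. These bounds persist on a tube whose width depends on $\gamma$.

For $v=u_x$ or $u_t$, differentiation of \eqref{ueq} gives $\mathcal L_0v+\partial_x\mathcal Gv=O(\sg_+)$. Here $\mathcal Gv=O(\zeta)v+O(\zeta)\partial_xB_+v$ takes values in the range of $B_+$, by (A1). On that range, $\mathcal G\mathcal K\partial_x$ has norm $O(\zeta)$. So $v=Sv-\mathcal K\partial_x\mathcal Gv+O(\sg_+)$ yields the first part of \eqref{dec}, with
\[
\mathcal S=\big(1-\mathcal K\partial_x(1+\mathcal G\mathcal K\partial_x)^{-1}\mathcal G\big)S.
\]

\step{Decoupling} Let $\beta=\operatorname{diag}(\beta_1,\beta_2)$. Equation \eqref{ueq} becomes $u_t+\mathcal Au_x=O(\sg_+)$, where
\[
\mathcal A=A-\beta\partial_x+\mathcal C,\qquad
\mathcal C=\big(df(U_++u)-A-\partial_x\circ(B(U_++u)-\beta)\big)\mathcal S.
\]
By \eqref{Sb}, $\mathcal C=-\mu(B_+-\beta)S+O(\zeta)$ is small in $\mathfrak A$. In particular $\mathcal A-\dot\delta$ has an inverse in $\mathfrak A$, and \eqref{gradu} follows from \eqref{ueq}.

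Put $d_i=a_i-\beta_i\partial_x$. We seek $H_1=(1,\mathcal Y)$ with $H_1\mathcal A=\Lambda_1H_1$. This means that $\Lambda_1=d_1+\mathcal C_{11}+\mathcal Y\mathcal C_{21}$ and
\[
d_1\mathcal Y-\mathcal Yd_2=\mathcal C_{12}+\mathcal Y\mathcal C_{22}-\mathcal C_{11}\mathcal Y-\mathcal Y\mathcal C_{21}\mathcal Y.
\]
The left side is inverted by $\mathcal T\mapsto-\int_0^\infty e^{\sigma d_1}\mathcal Te^{-\sigma d_2}\,d\sigma$. This map is bounded on $\mathfrak A$, because $e^{\sigma d_i}$ is $e^{\sigma a_i}$ times a translation in $x$ and $a_1<a_2$. The contraction principle gives a small $\mathcal Y$. The second row is found in the same way.

At $u=0$ all operators are multipliers, and pointwise $|\mathcal Y|\le C|\mathcal C|$. Thus $\Upsilon_i=\mathcal C_{ii}+O(|\mathcal C|^2)$, and $\mathcal C_{ii}$ involves only $\mu S_{12}$ or $\mu S_{21}$. By \eqref{Sb}, $|\Upsilon_i|\le C\sqrt\gamma|\mu|$. Since $S$ is diagonal at $\mu=0$, also $\Upsilon_i=O(\mu^2)$. We now fix $\gamma$ small.

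Finally, for constant $u$ the operator $\mathcal S$ fixes constants, and $\mathcal A$ acts on them as $df(U_++u)$. This gives the last assertions.
\end{proof}

The lemma remains true if $H_i$ is multiplied by $1+cu_j$, $j\ne i$, and $\Lambda_i$ is conjugated by this factor. We make this replacement, with a constant $c$ chosen in the proof of Proposition \ref{waves}. For large $N$ define
\[
\mathcal L_i=\partial_t+\partial_x\Lambda_i,\quad\Lambda_i'=\Lambda_i-a_i,\quad N_i=-N/\sqrt{\beta_i},\quad
Q_i=(1+N^2\mathcal L_i)^{-8},\quad Q_i'=N_i\Lambda_i'Q_i.
\]

\begin{lemma}\label{ker}
If $N$ is large and $\zeta$ is small depending on $N$, then $Q_i$ and $Q_i'$ satisfy \eqref{Q}, with $\nu_1=C_N\zeta$, in the variables $x'=(x-a_it)/(N\sqrt{\beta_i})$, $t'=t/N^2$.
\end{lemma}

\begin{proof}
At $u=0$, the symbol of $1+N^2\mathcal L_i$ is $1+\lambda'-\mu'^2+N^2\mu\Upsilon_i$. On $|\Re\mu'|\le1/4$, $\Re\lambda'\ge-1/4$, the last term is at most $|\mu'|^2/4$, and it tends to zero pointwise as $N\to\infty$. So the inverse $\mathcal R_0$ is $O((1+|\lambda'|+|\mu'|^2)^{-1})$. Shifting contours and using dominated convergence gives \eqref{Q} for $Q_i[0]$, where $E_0$ has symbol $(Q_i[0]-P)/\mu'^2$.

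In general the inverse is $\mathcal R=(1+N^2\partial_x\mathcal R_0\mathcal E_i)^{-1}\mathcal R_0$, and
\[
Q_i-Q_i[0]=-N^2\partial_x\sum_{j=1}^8\mathcal R_0^{\,j}\mathcal E_i\mathcal R^{9-j}.
\]
The sum gains nine derivatives and has norm $O_N(\zeta)$ for the same weights. The remaining kernel bounds follow.
\end{proof}

In the original variables, Proposition \ref{length} for the family $i$ gives
\begin{equation}\label{cont}
\bar\rho_t+(a_i\bar\rho+j)_x\le Cg^*,\qquad j=j'_x+j'',\qquad|j'|\le C\bar\rho,\qquad|j''|\le C_1\zeta\bar\rho,
\end{equation}
and $|j|/\bar\rho=O(1/N)$ uniformly in $N$. We fix $N$ so large that $|j|\le\frac14\min(|a_1|,|a_2|,a_2-a_1)\bar\rho$.

\subsection{Wave densities}
For $p=0,1,2$ let $V_i^p=\chi\,(\Lambda_i')^pH_iu_x$. Define
\begin{gather*}
\sv_i=\big(|V_i^0|+|\nabla V_i^0|+|V_i^1|+|V_i^2|\big)^*,\qquad
\sz_i=\big(\zeta|V_i^0|+|\nabla V_i^0|+|V_i^1|+|V_i^2|\big)^*,\\
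\sJ_i(X)=\iint_{s,s'\le t}e^{-\eta_0(|X-Y|+|X-Y'|)}|V_i^0(Y)V_i^1(Y')-V_i^1(Y)V_i^0(Y')|\,dY\,dY',\\
\sq=\sJ_1+\sJ_2+\sv_1\sv_2,\qquad\sr=\sJ_1+\sJ_2+\sz_1\sv_2+\sv_1\sz_2,
\end{gather*}
and $\sv=\sv_1+\sv_2$, $\sz=\sz_1+\sz_2$. The rate $\eta_0$ is small and independent of $N$, so we may assume that $e^{-\eta_0|X|}1_{t>0}\le K(x',t')$. The rate in $\sv_i$ and $\sz_i$ is fixed and small, depending on $N$. Then $\sr\le2\sq\le C\zeta\sv$. Each of these functions equals its own envelope at some rate, so \eqref{rates} applies to it.

\begin{proposition}\label{waves}
There are constants $c_i^p$, with $c_i^0=0$, such that
\begin{align}
V_i^p-Q_iV_i^p&=c_i^pV_1^0V_2^0+O(\sr^*+\sg)&&(p=0,1,2),\label{w1}\\
N_iV_i^{p+1}-Q_i'V_i^p&=O(\sr^*+\sg)&&(p=0,1).\label{w2}
\end{align}
There are functions $\Omega_i=1+O(\zeta)$, with $Q_i'\Omega_i=O(\zeta)$, such that for $\hat x\ge0$, modulo $O(\sz^*+\sg)$,
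\begin{gather}
\partial_xu_i=V_i^0,\qquad\partial_tu_i=-a_iV_i^0,\label{w3}\\
(1-Q_i)\Omega_i=[t,Q_i]V_i^0=8N^2V_i^0,\qquad[t,Q_i]V_i^1=[t,Q_i']V_i^0=0.\label{w4}
\end{gather}
For each large $N'$ there is an exponentially decaying causal kernel $K_{N'}$ of unit mass such that, for $\zeta$ small depending on $N'$,
\begin{equation}\label{w5}
\sv_i+N'\sz_i\le CK_{N'}*|V_i^0|+C_{N'}(\sq^*+\sg).
\end{equation}
Here $C$ is independent of $N'$, while the rates in the last term may depend on it.
\end{proposition}

\begin{proof}
We argue without the factor $\chi$ and with $\sg_+$ in place of $\sg$. By \eqref{gradu} and the decay of the kernels, inserting $\chi$ then produces errors $O(\sg)$.

\step{Linear terms} Let $\mathcal U_j$ be the $j$th column of $\mathcal S\mathbf H^{-1}$. It has a smooth, causal, exponentially decaying kernel. By \eqref{dec}, modulo $O(\sg_+)$,
\begin{equation}\label{rec}
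u_x=\sum_j\mathcal U_jV_j^0,\qquad u_t=-\sum_j\mathcal U_j(a_jV_j^0+V_j^1).
\end{equation}
So any admissible expression linear in $\nabla u$ is an integral of $V_j^0(Y)$ and $V_j^1(Y)$ against a decaying kernel. It costs $O(\sz^*)$ to drop $V_j^1$, replace $V_j^0(Y)$ by $V_j^0(X)$, and replace the kernel by its value at $u=0$. The expression may therefore be computed as though $u=0$ and $u_x=(V_1^0,V_2^0)$, $u_t=-Au_x$ were constant.

This gives \eqref{w3}. With the last assertion of Lemma \ref{diag}, it also gives
\[
\mathcal L_i(1+c'u_j)=V_i^0+\big(\partial a_i/\partial U_j+c'(a_i-a_j)\big)V_j^0+O(\sz^*+\sg_+),\qquad j\ne i.
\]
Choose $c'$ to cancel the second term, and put $\Omega_i=1+c'u_j$. We have $1-Q_i=\mathcal D_i\mathcal L_i$, where $\mathcal D_i=N^2\sum_{j=1}^8\mathcal R^j$. At $u=0$, both $\mathcal D_i$ and $[t,Q_i]$ multiply constants by $8N^2$, while $Q_i'$ and $[t,Q_i']$ annihilate them. This proves \eqref{w4} and the bound on $Q_i'\Omega_i$.

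\step{Source terms} With $H=(\Lambda_i')^pH_i$, \eqref{dec} gives, modulo $O(\sg_+)$,
\[
\mathcal L_iV_i^p=\partial_t(Hu_x)-\partial_x(Hu_t)=DH(u_t)u_x-DH(u_x)u_t.
\]
By \eqref{rec} and \eqref{DT}, this equals $\sum_{j,l}\iint q_{jl}(X;Y,Y')\Theta_{jl}(Y,Y')\,dY\,dY'$, where
\[
\Theta_{jl}=(a_l-a_j)V_j^0(Y)V_l^0(Y')+V_j^0(Y)V_l^1(Y')-V_j^1(Y)V_l^0(Y').
\]
The kernel $q_{jl}$ is obtained by inserting the kernels of $\mathcal U_j$ and $\mathcal U_l$ in $DH$. It is causal, and it and its $X$-derivatives are $O(e^{-\eta_0(|X-Y|+|X-Y'|)})$.

The terms $j=l$ and their derivatives are $O(\sJ_j)$. In the terms $j\ne l$, the replacements made above leave a constant times $V_1^0V_2^0$, with error $O(\sz_1\sv_2+\sv_1\sz_2)$. For $p=0$, multiplying $H_i$ by $1+cu_j$ changes this constant by $c(a_i-a_j)$. We choose $c$ so that the constant vanishes.

Now apply $\mathcal D_i$. The terms $j=l$ become $O(\sJ_j^*)$. The others keep their form, with a smaller rate and with the constant multiplied by $8N^2$. This is \eqref{w1}. Applying $N_i\Lambda_i'\mathcal D_i$ instead gives \eqref{w2}, since $\Lambda_i'[0]$ annihilates constants.

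\step{Smoothing} Write $V_i^0=Q_iV_i^0+\mathcal D_i\mathcal L_iV_i^0$ with $N'$ in place of $N$, and apply $1$, $\nabla$, $\Lambda_i'$ and $(\Lambda_i')^2$. Let $K_{N'}$ be $K$ in the variables of scale $N'$, normalized to unit mass. By the proof of Lemma \ref{ker}, the kernel of $Q_i$ is $O(K_{N'})$, and the other three kernels are $O(K_{N'}/N')$. For large $N'$, $K_{N'}*|V_i^0|$ equals its own envelope. This proves \eqref{w5}.
\end{proof}

\section{Nonlinear stability of Lax or undercompressive profiles}
Define
\[
\Var_\zeta(t)=\sup_x\Big(\int_x^{x+\zeta t}|w_x(y,t)|\,dy+\int_{t-\zeta t}^t|w_t(x,s)|\,ds\Big).
\]
Theorem \ref{main} follows from the next estimate, which improves both the amplitude and the variation.

\begin{lemma}\label{key}
There is $M\ge1$ such that, for every $C_*\ge2$, there are $\zeta_0,c_0>0$ with the following property. Let $\zeta\le\zeta_0$ and $T_0\ge\zeta^{-3}$, and let $w$ be a solution on $[0,T]$ with
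\begin{enumerate}
\item[(B1)] $\|w(t)\|\le\zeta$ for $0\le t\le T$;
\item[(B2)] $\Var_\zeta(t)\le M\zeta$ for $T_0\le t\le T$;
\item[(B3)] $|\int_Iw(x,0)\,dx|\le c_0\zeta|I|$ for all intervals with $|I|\ge T_0$.
\end{enumerate}
Then $\|w(t)\|\le\zeta/C_*$ and $\Var_\zeta(t)\le M\zeta/2$ for $T_0^5\le t\le T$.
\end{lemma}

\begin{proof}
Constants $C$ are independent of $M$, while $C_M$ may depend on it. The symbol $o(\cdot)$ refers to $\zeta,c_0\to0$, with $M$ and the auxiliary parameters $\vartheta,\varsigma,\sigma$ fixed. It is uniform in $T_0$, $T$, $w$ and position. Let $R\to\infty$ and $\epsilon\to0$ so slowly that $R'\zeta\to0$ in Lemma \ref{layer}.

At time $t$ put $\ell=\zeta t$. For $t\ge T_0$ we have $\ell\ge t^{2/3}\ge\zeta^{-2}$. Hence the terms $e^{-\eta t}$, and the contributions to envelopes and convolutions from distances beyond $\sqrt\ell$, are negligible in all integrals below. We omit them. A \emph{segment at time $t$} is an arc of length at most $\ell$, with its top at time $t$, that is horizontal ($s$ constant) or vertical ($\hat x$ constant).

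\step{Linear bounds} For segments $\Gamma$ at times $t\ge2T_0$,
\begin{equation}\label{lb}
\int_\Gamma(\sv^*+\sg)\le C_M\zeta,\qquad\int_\Gamma(\sz^*+\sg)=o(\zeta)\ \text{ if }|\hat x|\ge R\text{ on }\Gamma.
\end{equation}
For vertical $\Gamma$, the first bound follows from \eqref{gradu}, \eqref{damp2} and (B2). For horizontal $\Gamma$, it follows from (B2), Lemma \ref{outer} and the inequality $\sv\le C\int_{s\le t}e^{-\eta|X-Y|}|u_x|\,dY+C\sg$, a consequence of \eqref{dec}. By \eqref{w5} and $\sq\le C\zeta\sv$, the second integral is at most $C_M\zeta\big(1/N'+C_{N'}(\zeta+e^{-\eta_{N'}R})\big)$ for each large $N'$. So it is $o(\zeta)$.

\step{Interaction bounds} For boxes $\Box=[x_0-\ell,x_0+\ell]\times[t-\ell,t]$ with $t\ge T_0^2$, we claim that
\begin{equation}\label{ib}
\int_\Box\sq\le C_M\zeta^2,\qquad\int_\Box\sr=o(\zeta^2)\ \text{ if }|x_0-\delta(t)|\ge3\ell.
\end{equation}
Let $\Sigma(t)=\sup_{x_0}\int_\Box\sq$ and $\Sigma'=\sup_{[t/2,t]}\Sigma$, for $t\ge4T_0$. Let $\theta$ be a cutoff at scale $\ell$, equal to $1$ within $\ell/2$ of $\Box$ and supported within $\ell$ of it. By \eqref{w1} and \eqref{w2},
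\[
F_i=\theta\,(V_i^0,N_iV_i^1),\qquad G_i=\theta\,(V_i^1,N_iV_i^2)
\]
are strict pairs on $\{s\le t\}$. Their sources are $C(\sq^*+\sg+\sv^*/\ell)$ and $C(\sq^*+\sg+\sz^*/\ell)$, localized near the support of $\theta$. By \eqref{lb}, both pairs have $L^\infty_tL^1_x$ norm at most $C_M\zeta$, and the envelopes of their sources have $L^1$ norm at most $C_M(\zeta+\Sigma')$. Proposition \ref{area} gives $\int_\Box\sJ_i\le C_M\zeta(\zeta+\Sigma')$.

Let $\bar\rho_i$ be the function in \eqref{cont} for $F_i$, with $e=0$. The speed of $\bar\rho_2$ exceeds that of $\bar\rho_1$ by at least $(a_2-a_1)/2$. Differentiating $\iint_{x<y}\bar\rho_2(x)\bar\rho_1(y)$ in time, for arbitrary delayed translates, gives
\begin{equation}\label{trans}
\int_{s\le t}\bar\rho_1(Y-Z)\,\bar\rho_2(Y-Z')\,dY\le C_M\zeta(\zeta+\Sigma')
\end{equation}
for all $Z,Z'$ in the closed upper half-plane.

Near $\Box$ we have $|V_i^0|\le C\bar\rho_i+C(\sq^*+\sg)$. Insert this in \eqref{w5}, and bound the other factor by $C\zeta$ in every term that contains a source. Then \eqref{trans} gives $\int_\Box\sv_1\sv_2\le C_M\zeta(\zeta+\Sigma')$.

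Thus $\Sigma(t)\le C_M\zeta(\zeta+\Sigma')$. Since $\Sigma\le CT_0^2$ on $[2T_0,4T_0]$, iteration over dyadic time intervals gives $\Sigma\le C_M\zeta^2$ for $t\ge T_0^2/2$.

If $|x_0-\delta(t)|\ge3\ell$, then by \eqref{lb} the norms of $G_i$ and of its source are $o(\zeta)$, so $\int_\Box\sJ_i=o(\zeta^2)$. In the same boxes, \eqref{w5} and \eqref{trans} give $\int_\Box(\sz_1\sv_2+\sv_1\sz_2)\le C_M\zeta^2(1/N'+C_{N'}\zeta)$. This proves \eqref{ib}.

\step{Transport} From now on $t\ge4T_0^2$. Fix a family $i$, a point $X_0=(x_0,t)$, $\vartheta\in(0,1]$ and $t_0\in[t/2,t-\ell]$. Enlarge $C_1$ in \eqref{cont} so that $C_1\ge|a_i|+2$. Let $\psi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\psi(x,s)=\psi_0\Big(\frac{|x-x_0-a_i(s-t)|-C_1\zeta(t-s)}{C_1\vartheta\ell}\Big).
\]
Let $\Delta$ be the trapezoid $\operatorname{supp}\psi\cap\{t_0\le s\le t\}$, and $\Delta_0$ its base. It is covered by $C/\zeta$ boxes, of which only a bounded number lie near the shock, since $a_i\ne0$. Hence
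\begin{equation}\label{tube}
\int_\Delta(\sr^*+\sz^*/t)=o(\zeta).
\end{equation}

Test \eqref{cont} with $\psi$, for any $\rho\le C(\sv+1/t)$. Since $\psi_s+a_i\psi_x=-C_1\zeta|\psi_x|$, the term $j''$ is absorbed. The term $j'$ contributes at most $C_M\zeta t/(\vartheta\ell)^2=o(\zeta)$. So
\begin{equation}\label{test}
\int\psi\bar\rho(t)\,dx\le\int\psi\bar\rho(t_0)\,dx+C\int_\Delta g^*+o(\zeta).
\end{equation}

Take $F=(V_i^0,N_iV_i^1)$ and $e=0$. The term $c_i^1V_1^0V_2^0$ in \eqref{w1} is at most $C\zeta|F|$, so it is allowed in \eqref{pair}. It occurs only in the second component. Its contribution to $n\cdot(F-Q_iF)$ is therefore at most
\begin{equation}\label{nil}
C|F^1||V_1^0V_2^0|/|F|\le C|V_i^1||V_j^0|\le C\sr,\qquad j\ne i.
\end{equation}
So \eqref{cont} holds with $g=C(\sr^*+\sg)$. Also $|V_i^0|\le C(\bar\rho+\sz^*)$ and $\bar\rho\le C(|V_i^0|+\sz^*)$.

Let $\Gamma\subset\{\hat x\ge R\}$ be a segment at time $t$ through $X_0$, of length at most $\vartheta\ell$, and let $x_1=\min_\Gamma\hat x$. Replace $\psi$ by $\psi\psi_1(\hat x)$, where $\psi_1$ passes between $0$ and $1$ on $[x_1-1,x_1]$ and $a_i\psi_1'\le0$. If $a_i>0$ and $\Gamma$ is horizontal, take $\psi_1=1$ instead.

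This adds $c\iint\psi|\psi_1'|\bar\rho$ to the left of \eqref{test}, which controls $\int_\Gamma\bar\rho$ for vertical $\Gamma$. The cross term $\psi_x\psi_1'j'$ contributes $o(\zeta)$. If $a_i<0$, the weight vanishes for $\hat x\le R-1$, so $\sg$ contributes $o(\zeta)$ as well. Provided $|\hat x|\ge R$ on $\Delta_0$, we obtain
\begin{equation}\label{tr}
\int_\Gamma|V_i^0|\le C\int_{\Delta_0}|V_i^0|+C\,1_{a_i>0}\int_Jh\,ds+o(\zeta).
\end{equation}
Here $J$ is the interval of times at which $\Delta$ is within $\sqrt\ell$ of the shock, and $|J|\le C(\vartheta\ell+\zeta(t-t_0))$.

\step{One-sided bound} For $0<\varsigma\le1/2$, call $X_0$ \emph{$\varsigma$-free} if the trapezoid with $\vartheta=1$ and $t_0=(1-\varsigma)t$ lies in $\{\hat x\ge\ell\}$. We claim the following form of Oleinik's inequality at such a point:
\begin{equation}\label{ol}
\int_I(\partial_xu_i)_+(x,t)\,dx\le\frac{2|I|}{\varsigma t}+o(\zeta),\qquad I\subset[x_0-\ell,x_0+\ell].
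\end{equation}
Let $\sigma\in(0,1)$ and $\tau=(s-t_0)/t$. On $\{s\le t\}$ set
\[
y=\tau V_i^0-\Omega_i/t,\qquad F^0=(y,\sigma V_i^0),\qquad F^1=N_iV_i^1\,(\tau,\sigma).
\]
Then $|F|\ge\sigma|V_i^0|$ and $|F|\ge c\sigma/t$.

By \eqref{w4}, the two terms $8N^2V_i^0/t$ in $(1-Q_i)y$ cancel. So for $\hat x\ge0$, the errors in \eqref{pair} are $O(\sr^*+\sz^*/t+\sg)$, apart from a multiple of $V_1^0V_2^0$ in $F^1-Q_iF^1$ and the term $Q_i'\Omega_i/t$ in $F^1-Q_i'F^0$. These two are at most $C\zeta|F|/\sigma\le\nu|F|$, and the first satisfies \eqref{nil} with an extra factor $1/\sigma$. For $\hat x<0$ the errors are bounded, and that region is too far from $\Delta$ to matter.

Apply \eqref{test} to $\rho=|F|+y\ge2y_+$. Since $\Omega_i>0$, we have $\rho\le(2|\tau|+\sigma)|V_i^0|+C|V_i^1|$, and $\tau=0$ at $s=t_0$. So \eqref{lb} and \eqref{tube} give $\int_I\bar\rho(t)\le C_M\sigma\zeta+o(\zeta)$. Averaging $y$ against the positive kernel $\Pi$ gives $\varsigma V_i^0\le2/t+C\bar\rho+C\sz^*$ at time $t$. As $\sigma$ is arbitrary, \eqref{ol} follows from \eqref{w3}.

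\step{Averages} Put $\mathsf p(s)=\sup_xe^{-\eta|x|}(|w|+|w_x|+|w_{xx}|)(x,s)\le C\zeta$. We claim that
\begin{equation}\label{av}
\int_Iu_i(x,t)\,dx=o(\zeta\ell)\qquad\text{for intervals }I\subset\{\hat x\ge R\},\ |I|\le\ell,
\end{equation}
in two cases: if $a_i<0$ and $t\ge T_0^3$; and if $a_i>0$, $t\ge T_0^4$, and $\mathsf p=o(\zeta)$ on $[4T_0^3,T]$.

It suffices to treat an arbitrary sequence with $\zeta,c_0\to0$, and we may pass to subsequences. With $x_0\in I$, introduce
\[
\xi=\frac{x-x_0-a_i(s-t)}\ell,\qquad\tau=\frac st,\qquad Z=\frac{\chi w}\zeta.
\]
The function $U_++\chi w$ solves \eqref{eq} with an error $O(e^{-\eta|\hat x|}\mathsf p)$. Its flux is $f(U_+)+A\chi w-B_+(\chi w)_x+O(\zeta^2)$, and $t/\ell^2\to0$. So for each test function $\phi(\xi)$,
\begin{equation}\label{lip}
\Big|\int\phi\,\big(Z_i(\tau_2)-Z_i(\tau_1)\big)\,d\xi\Big|\le C_\phi|\tau_2-\tau_1|+o(1)
+\frac C{\zeta\ell}\int_{\tau_1t}^{\tau_2t}\!\!\int|\phi|e^{-\eta|\hat x|}\mathsf p\,dx\,ds.
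\end{equation}
If $a_i>0$, the last term is $o(1)$: the support of $\phi$ spends a time $O(\ell)$ near the shock, and $T_0^3=o(\ell)$. If $a_i<0$, it is $o(1)$ when $\tau_2<1$, and also when $\tau_2=1$ and $\phi$ is supported in the image of $I$. By (B3), $Z_i(0)\rightharpoonup0$.

Let $\tau_0$ be the limit of the value of $\tau$ at which the line $\xi=0$ meets the shock, with $\tau_0=0$ if they do not meet in $[0,t]$. For $\tau<\tau_0$, $Z$ is eventually zero on bounded sets of $\xi$. For $\tau_0<\tau<1$, the distance to the shock is of order $t$, and we may replace $\chi w$ by $u$.

In the latter range, $\partial_\xi Z_i$ is locally bounded in $L^1$ by (B2). With the equation, this makes $Z_i$ compact in $L^1_{\rm loc}$; let $Z_\infty$ be a limit. For $j\ne i$ and $m=1,2$, \eqref{w3} and \eqref{lb} give
\[
\big(\zeta\partial_\tau+(a_j-a_i)\partial_\xi\big)Z_j^m\to0\quad\text{in }L^1_{\rm loc}.
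\]
The weak limits of $Z_j$ and $Z_j^2$ therefore depend only on $\tau$. Expanding $f_i$ to second order and using \eqref{ol}, we find for $\tau_0<\tau<1$ that
\[
\partial_\tau Z_\infty+\partial_\xi\big(\tfrac12Z_\infty^2+b(\tau)Z_\infty\big)=0,\qquad
\partial_\xi Z_\infty\le\frac C{\tau-\tau_0},
\]
with $Z_\infty$ and $b$ bounded. By \eqref{lip}, $Z_\infty\rightharpoonup0$ as $\tau\downarrow\tau_0$.

A shift of $\xi$ removes $b$. The potential of $Z_\infty$ is then a Lipschitz, semiconcave solution of $\Psi_\tau+\frac12\Psi_\xi^2=0$ with constant initial data. Such solutions are unique \cite[\S3.3.3]{E}, so $Z_\infty=0$. Now \eqref{lip} with $\tau_2=1$ and $\tau_1\uparrow1$ gives \eqref{av}.

Where both \eqref{ol} and \eqref{av} hold, compare $u_i(x,t)$ with its averages over intervals of length $\vartheta\ell$ on either side of $x$. Since $\vartheta$ is arbitrary, $u_i=o(\zeta)$ within $\ell/2$ of a $\varsigma$-free point. The negative variation then equals the positive variation up to $o(\zeta)$. So, for intervals $I$ there,
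\begin{equation}\label{free}
\int_I|V_i^0|\,dx\le\frac{4|I|}{\varsigma t}+o(\zeta).
\end{equation}

\step{Incoming waves} Let $a_i<0$ and $t\ge2T_0^3$. Take $t_0=t-C_2\ell$ in \eqref{tr}, with $C_2$ large. The base $\Delta_0$ has length at most $C\vartheta\ell$ and consists of $\frac12$-free points. By \eqref{free},
\begin{equation}\label{in}
\int_\Gamma|V_i^0|\le C\vartheta\zeta+o(\zeta)
\end{equation}
for every segment $\Gamma\subset\{\hat x\ge R\}$ of length at most $\vartheta\ell$. With \eqref{av} and \eqref{w3}, this gives $|u_i|\le C\vartheta\zeta+o(\zeta)$. Hence $u_i=o(\zeta)$ on $\hat x\ge R$. The same holds for the incoming fields on the left.

\step{The shock layer} We have $\mathcal Pw=O(\zeta^2)$ and $|\mathcal Pw_t|\le C\zeta((w_t)^\sharp+h)$. For $\hat x\ge R$, Lemma \ref{outer} and \eqref{w3} give
\begin{equation}\label{wt}
w_i=u_i+o(\zeta),\qquad\partial_tw_i=-a_iV_i^0+O(\sz^*+\sg).
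\end{equation}
Apply Lemma \ref{layer} to $w$ with $p=\infty$ and to $w_t$ with $p=1$. Its last two terms are $o(\zeta)$, by (B1), (B2) and \eqref{damp2}. For $t\ge4T_0^3$ we obtain
\begin{equation}\label{lay}
\sup_{|x|\le R}|w(x,t)|=o(\zeta),\qquad
\sup_{|x|\le R}\int_{t-\vartheta\ell}^t|w_t(x,s)|\,ds+\int_{t-\vartheta\ell}^th\,ds\le C\vartheta\zeta+o(\zeta).
\end{equation}
The bound on $h$ uses \eqref{damp2} again, where the region $|y|>R$ contributes $C_Me^{-\eta R}\zeta$. By interpolation, $\mathsf p=o(\zeta)$. Thus \eqref{av} and \eqref{free} hold for the outgoing fields when $t\ge T_0^4$.

\step{Outgoing waves} Let $a_i>0$, $t\ge2T_0^4$, and $\varsigma=c\sqrt\vartheta$ with $c$ small. Let $\Gamma$ be as in \eqref{in}.

If $\hat x\ge(a_i+2)\varsigma t$ at $X_0$, take $t_0=t-\ell$ in \eqref{tr}. The base consists of $\varsigma$-free points and $J$ is empty. So \eqref{free} bounds the right side by $C\vartheta\zeta/\varsigma+o(\zeta)$.

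Otherwise take $t_0=t-C\varsigma t\ge t/2$, with $C$ so large that the base lies in $\{\hat x\le-\ell\}$. Then $V_i^0=0$ on $\Delta_0$ and $|J|\le C\sqrt\vartheta\,\ell$, so \eqref{lay} applies.

In both cases
\begin{equation}\label{out}
\int_\Gamma|V_i^0|\le C\sqrt\vartheta\,\zeta+o(\zeta).
\end{equation}
As before, it follows that $u_i=o(\zeta)$ on $\hat x\ge R$.

\step{Conclusion} We have shown that $|w(t)|_{L^\infty}=o(\zeta)$ for $t\ge2T_0^4$. By \eqref{damp1}, $\|w(t)\|=o(\zeta)$ for $t\ge T_0^5$.

This statement does not involve $R$. We may therefore repeat the argument with $R$ growing so slowly that $\int_{-R}^R|w_x|=o(\zeta)$ for $t\ge T_0^5$. Now \eqref{in}, \eqref{lay} and \eqref{out} with $\vartheta=1$, together with \eqref{w3} and \eqref{wt}, give $\Var_\zeta(t)\le C\zeta+o(\zeta)$. As $C$ is independent of $M$, we take $M=4C$, and then $\zeta_0$ and $c_0$ small.
\end{proof}

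\begin{proof}[Proof of Theorem \ref{main}]
Let $C_*\ge2$ exceed the growth factor of the local theory. Put $\zeta=\eps^{1/50}$ and $T_0=\zeta^{-3}$, so that (B3) holds for small $\eps$.

Apply Duhamel's formula to \eqref{pert}, and remove the multiple of $\bar U'$ by the projection $1-\bar U'\langle\varphi,\cdot\rangle$. By Proposition \ref{lin}(i) and \eqref{damp1}, the function $E(t)=\sup_{s\le t}\|w(s)\|$ satisfies
\[
E(t)\le C(1+t)\eps+C(1+t)^2E(t)^2.
\]
Since $T_0^{15}\eps=\zeta^5$, induction over unit time steps gives $E(T_0^5)\le CT_0^5\eps$. Hence (B1) and (B2) hold up to $T=T_0^5$.

Whenever they hold up to some $T\ge T_0^5$, Lemma \ref{key} improves them. The local theory and the continuity of $\Var_\zeta$ then extend them beyond $T$. So they hold for all time, which gives \eqref{stab}. Covering the intervals in \eqref{var} by segments of length $\zeta s$ gives that estimate too; times before $T_0$ contribute at most $\zeta$.

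By \eqref{Weq}, $\int_Iw$ changes by at most $Ct$ in time $t$, whatever the interval $I$. So $\fm(w(t))=\fm$ for all $t$, which is the lower bound in \eqref{asym}.

For the upper bound, suppose that after a shift of the time origin (B1) and (B2) hold for all $T$, with some $\zeta\le\zeta_0$ and some $T_0$. If $\fm<c_0\zeta$, then (B3) holds once $T_0$ is enlarged. By Lemma \ref{key}, (B1) and (B2) then hold with $\zeta/2$ in place of $\zeta$, after a further shift by $T_0^5$. Repeating this as long as $\fm<c_0\zeta$ gives $\limsup\|w(t)\|\le\fm/c_0$. Since $|\dot\delta|\le C\|w\|$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ns}]
Let $s$ be the shock speed. The shock is of Lax type, $s\ne0$, and $s\bar v'>0$. Hypotheses (A1)(b), with $\alpha=-s$, and (A2), (A3), (H1) are immediate. Condition ($\mathcal D$) is equivalent to transversality of the profile, the Lopatinski condition, and the absence of nonzero eigenvalues with $\Re\lambda\ge0$ \cite{MZ2,RZ}. The first holds because the profile equation is scalar. The second holds because the jump, which is parallel to $(1,-s)$, is not an eigenvector at either endstate.

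For the third we use the effective velocity $u-b(v)v_x$, as in \cite{VY,HH}. An eigenfunction with $\lambda\ne0$ has zero integral. The antiderivatives $\phi,\psi$ of its volume and effective velocity therefore decay, and they satisfy
\[
\lambda\phi-s\phi'-\psi'=(b(\bar v)\phi')',\qquad\lambda\psi-s\psi'+p'(\bar v)\phi'=0.
\]
Multiplying by $\bar\phi$ and $\bar\psi/|p'|$, adding, and integrating gives
\[
\Re\lambda\int\Big(|\phi|^2+\frac{|\psi|^2}{|p'|}\Big)+\int b|\phi'|^2+\int\frac{s\bar v'p''}{2(p')^2}|\psi|^2=0.
\]
For $\Re\lambda\ge0$ this forces $\phi=\psi=0$.
\end{proof}

\end{document}
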